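\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\bp}{\mathbf p}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bT}{\mathbf T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
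\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\title{Generic singularities of multivalued harmonic functions\\ and $1$-forms in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Much of the theory of $\Z_2$-harmonic functions and $1$-forms assumes a smooth, non-degenerate branching set. We determine the generic singularities in dimension three for the forms that come from harmonic maps to trees, a class containing all limits of flat $SL(2,\C)$ connections. For a fixed action on a tree and a generic metric on a closed $3$-manifold, the branching set is a finite $C^1$ graph, the form is non-degenerate along the edges, and each vertex is modelled on the tetrahedral example of Taubes and Wu. The same local structure holds in Euclidean domains for generic boundary values. When the tree is trivalent, there are no vertices.
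\end{abstract}

\section{Background and Introduction}

A $\Z_2$-harmonic $1$-form is a closed and coclosed $1$-form $\omega$, defined outside a closed set $Z$ and valued in a flat real line bundle $\Lc$, whose norm extends H\"older continuously by zero over $Z$. We include all zeros of $\omega$ in $Z$. The best understood case is that of a smooth branching locus $\Sigma\subset Z$ of codimension two, along which
\begin{equation}\label{eqn:nondeg}
\omega\sim d\Re(\bB z^{3/2}),\qquad \bB\neq0,
\end{equation}
in a normal complex coordinate $z$. Many results depend on this description.
\begin{enumerate}
\item It is the hypothesis of Donaldson's deformation theory \cite{DonDef}. Its analogue for spinors is the hypothesis of Parker's \cite{Parker}.
\item It is needed for He's branched special Lagrangians \cite{He}, and it is built into Donaldson's picture of collapsing $G_2$-manifolds \cite{DonAd}.
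\item Li--Mashayekhi--Zhang \cite{LMZ} characterise the functions of Donaldson \cite{DonTw} and Yan \cite{Yan} on $\R^n$ among those with smooth compact $\Sigma$. They deduce $\bB\ne0$ from Almgren's frequency function and the quadratic growth at infinity.
\end{enumerate}
On a general manifold nothing keeps the frequency small, and there are many other singularities. Taubes--Wu \cite{TW1} found homogeneous examples on $\R^3$ branched along unions of rays, and Chen--He \cite{CH1} found infinitely many more. The question, going back to Taubes \cite{TauZ}, is whether \eqref{eqn:nondeg} holds for a generic metric, and if not, which singularities remain.

\begin{rmk}
The closest earlier results are the following.
\begin{itemize}
\item (\emph{Size of $Z$}) In dimension three, $Z$ is rectifiable with locally finite length \cite{TauZ,Zhang}.
\item (\emph{Regularity near a given model}) For maps from Euclidean domains to trees, Ognibene--Velichkov \cite{OV} treat the model \eqref{eqn:nondeg} and \cite{Tj} treats the tetrahedral model. See also \cite{Krummel,LPZ}.
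\item (\emph{Perturbation}) He--Salm \cite{HS} study metric perturbations of degenerate forms whose branching set is already smooth. Generic singularities of planar maps to trees are studied in \cite{LMNS}.
\item (\emph{Rigidity}) The tetrahedral example has no small deformations other than rotations and multiples \cite{CH1,HHS}.
\end{itemize}
\end{rmk}

We answer the question in dimension three for the forms $\omega=dU$, where $U$ is a harmonic map to an $\R$-tree. By He--Wentworth--Zhang \cite{HWZ}, every form in Taubes' compactification \cite{TauP} of the space of flat $SL(2,\C)$ connections arises in this way from an equivariant map on the universal cover.

There are two branched models. The first is $\bY=\Re(x_1+ix_2)^{3/2}$. For the second, divide $\R^3$ into the four cones over the faces of a regular tetrahedron centred at the origin. Place on each cone a copy of the same positive homogeneous harmonic function with zero boundary values, and change sign across the walls. This gives the Taubes--Wu function $\bT$, branched along four rays, of degree $\alpha_{\bT}\approx1.826$. Each spherical face strictly contains a cap congruent to $\{x_3>1/\sqrt3\}$, which is a nodal domain of $3x_3^2-|x|^2$, so $\alpha_{\bT}<2$.

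\begin{Def}
We say that $\omega=dU$ is of \emph{Plateau type} if $Z$ is the disjoint union of the following two sets.
\begin{itemize}
\item A discrete set, near each point of which $\omega$ is the differential of a single-valued Morse function.
\item A locally finite embedded graph $\Sigma$, possibly with circle components, whose edges are $C^1$ up to their endpoints and whose vertices are $4$-valent. At each $x\in\Sigma$ there are normal coordinates $y$ and constants $c,\kappa>0$ with
\[
d(U(y),U(x))=\begin{cases}c|\bY(y)|+\Oc(|y|^{3/2+\kappa})&\text{if $x$ is interior to an edge,}\\ c|\bT(y)|+\Oc(|y|^{\alpha_{\bT}+\kappa})&\text{if $x$ is a vertex.}\end{cases}
\]
\end{itemize}
\end{Def}
The level set through a point of $\Sigma$ then has one of the two singularities of a soap film \cite{Taylor}.

\begin{thm}\label{mainthm}
Let $M$ be a closed $3$-manifold, and let $\pi_1(M)$ act isometrically on a complete $\R$-tree $\Tc$, with no fixed point and no fixed end. There is a residual set of smooth metrics on $M$ for which the following holds. If $U:\widetilde M\to\Tc$ is an equivariant harmonic map, then $dU$ is either an ordinary single-valued harmonic $1$-form or of Plateau type. If $\Tc$ is simplicial, this holds on an open dense set of metrics.
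\end{thm}

A \emph{pod} is a finite union of half-lines, called legs, joined at a point $o$. We regard it as the union of the positive coordinate axes in a Euclidean space.

\begin{thm}\label{thm:dir}
Let $\Omega\subset\R^3$ be a smooth bounded domain and $P$ a pod. For a residual set of maps $\partial\Omega\to P$ in the Lipschitz topology, the differential of the harmonic extension is of Plateau type in $\Omega$.
\end{thm}

\begin{cor}\label{cor:main}
Let $M$ be a closed oriented $3$-manifold.
\begin{enumerate}
\item[\textnormal{(1)}] If at most three directions leave each point of $\Tc$, the branching set in Theorem \ref{mainthm} is a $C^1$ link along which the form is non-degenerate. In particular, an open dense set of metrics on $L(3,1)\#L(3,1)$ carry such a form with non-empty branching set.
\item[\textnormal{(2)}] If $M$ is a Haken or reducible rational homology sphere, an open dense set of metrics carry a form of Plateau type.
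\item[\textnormal{(3)}] For a residual set of metrics, the forms which are single-valued or of Plateau type are dense in the boundary of Taubes' compactification.
\end{enumerate}
\end{cor}

\begin{rmk}
Vertices cannot be removed from Theorem \ref{thm:dir}. The three legs which meet along an edge do not change along it, while the four rays of $\bT$ carry four different triples. So a map of Plateau type close to $\bT$ has a vertex.

We do not treat spinors, or forms which do not come from trees, such as those on $S^3$ in \cite{CH2}. We also leave aside the local question of higher regularity of the edges.
\end{rmk}

\subsection{Proof Strategy}
A tangent cone of degree $\alpha$ carries a line bundle, whose homogeneous harmonic sections have degrees $\beta_1\leqslant\beta_2\leqslant\cdots$. The sections of degree less than $\alpha$ dominate the cone at small scales. At most three of them come from translations, so a singularity should be removable when $\beta_4<\alpha$. The proof has three parts.
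\begin{itemize}
\item \textbf{Topological part.} We show that $\beta_4<\alpha$ for every singular cone except $\bY$ and $\bT$. Counting nodal domains, as in \cite{HHOT2}, reduces this to finding the configurations of four points on $S^2$ with a triple first eigenvalue. A positivity identity shows that all of them count with the same sign, and a characteristic class on the configuration space bounds their number by two. The two labelled regular tetrahedra exhaust this bound.

\item \textbf{Analytical preparations.} To follow a perturbation through infinitely many scales, we need the tangent cone to be unique. We use Simon's method \cite{Simon}. The reduced energy need not be analytic, because branch points can collide. We show that it is definable in an o-minimal structure, so that Kurdyka's gradient inequality \cite{Kurdyka} applies.

\item \textbf{Perturbative part.} Comparing the growth of a perturbation with that of the cone is familiar from minimal hypersurfaces and the obstacle problem \cite{HardtSimon,FRS,LiWang,CMS}. Here we have no ordering of solutions, and we use four parameters at once. If a singular point $x_s$ with $\beta_4<\alpha$ persists for all small $s\in\R^4$, we prove that $s$ is a H\"older function of $x_s\in\R^3$. Dimension theory then gives a contradiction.
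\end{itemize}

\textbf{Organisation}. Section \ref{sec:prelim} collects facts about harmonic maps to trees and about cones. Sections \ref{sec:top}, \ref{sec:an} and \ref{sec:pert} contain the three parts above. Two questions are raised at the end.

\section{Preliminaries}\label{sec:prelim}

\subsection{Harmonic maps to trees}
Trees are complete $\R$-trees, and harmonic means locally energy minimising. Equivariant harmonic maps minimise energy among equivariant maps. When the target varies, limits are taken in an ultralimit of the targets, which is again a tree.

\begin{thm}[\cite{GS,KS1,KS2,Sun,Zhang,HWZ}]\label{thm:basic}
Let $U$ be a non-constant harmonic map from a connected Riemannian $3$-manifold to a tree.
\begin{enumerate}
\item[\textnormal{(1)}] $U$ is locally Lipschitz, with interior bounds in terms of $\|d(U,q)\|_{L^2}$ for any $q$. Bounded sequences of harmonic maps, for smoothly convergent metrics, subconverge locally uniformly and in energy to harmonic maps. If $U'$ is harmonic for the same metric, $d(U,U')^2$ is subharmonic.
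\item[\textnormal{(2)}] Put
\[
N(x,r)=\frac{r\int_{B_r(x)}|dU|^2}{\int_{\partial B_r(x)}d(U,U(x))^2}.
\]
Then $e^{Cr^2}N(x,r)$ is non-decreasing. Its limit $\ord(x)$ at $r=0$ is upper semicontinuous in the point, the map and the metric. It is either $1$ or at least a fixed constant greater than $1$.
\item[\textnormal{(3)}] Each $x$ has a neighbourhood whose image is isometric to a subset of a pod centred at $U(x)$. Let $U_{x,r}(y)=U(\exp_xry)$, with the target rescaled so that $\int_{S^2}d(U_{x,r},U(x))^2=1$. As $r\to0$ these maps subconverge to homogeneous harmonic maps of degree $\ord(x)$.
\item[\textnormal{(4)}] The closed set $Z=\{\ord>1\}$ has locally finite $\mathcal H^1$-measure. The function $|dU|$ is continuous, with zero set $Z$. Near any point outside $Z$, the map $U$ is a harmonic function with values in a geodesic.
\end{enumerate}
\end{thm}

The tangent lines of these geodesics form the bundle $\Lc$. The set $Z$ has zero capacity and does not locally disconnect. So locally bounded harmonic sections of $\Lc$ lie in $W^{1,2}_{\rm loc}$, and we may integrate by parts across $Z$.

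Suppose that harmonic maps $U_j,U_j'$ have the same target $\Tc_j$ and both converge to $U$. Over a compact subset of the complement of $Z$, they eventually have order $1$, by (2), and their bundles are identified with $\Lc$. Two nearby segments in a tree coincide away from their ends. Hence $U_j'-U_j$ is defined there as a section of $\Lc$, with norm $d(U_j,U_j')$.

\begin{lem}\label{lem:lin}
In this situation let $g_j,g_j'\to g$ be the metrics. Suppose that $\|d(U_j,U_j')\|_{L^2}\leqslant C\eps_j$ with $\eps_j\to0$. Suppose also that $(g_j'-g_j)/\eps_j\to h$ smoothly, with supports in a fixed compact set $K$ disjoint from $Z$. Then a subsequence of $(U_j'-U_j)/\eps_j$ converges smoothly off $Z$ to a locally bounded section $\phi$, with
\begin{equation}\label{eqn:lin}
\Delta\phi=\dv\big((h-\tfrac12(\operatorname{tr}h)g)\nabla U\big).
\end{equation}
Moreover $d(U_j,U_j')/\eps_j\to|\phi|$ in $L^2_{\rm loc}$.
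\end{lem}
\begin{proof}
Off $Z$ this follows from linear elliptic estimates. Off $K$ the functions $d(U_j,U_j')^2/\eps_j^2$ are subharmonic, hence locally bounded. Dominated convergence gives the last statement.
\end{proof}

\subsection{Cones and their spectra}
For a finite set $\bp\subset S^2$ of even size, let $\Lc_\bp$ be the flat real line bundle with monodromy $-1$ around each point of $\bp$. Let $\mu_j=\beta_j(\beta_j+1)$, with $0\leqslant\beta_1\leqslant\beta_2\leqslant\cdots$, be the eigenvalues of $-\Delta$ on $W^{1,2}(\Lc_\bp)$. We identify an eigensection with its homogeneous harmonic extension to $\R^3$, of degree $\beta_j$.

At $p\in S^2$ choose a positive orthonormal basis $(e_1,e_2,p)$, and put $\nu_p=e_1+ie_2$, $z=\nu_p\cdot x$ and $t=p\cdot x$. Dot products are complex bilinear. Near $p\in\bp$, an eigensection is an odd real analytic function of the square root of a stereographic coordinate. Its Taylor series gives
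\begin{equation}\label{eqn:exp}
\phi=\Re\big(\bA_p\,t^{\beta-1/2}z^{1/2}+\bB_p\,t^{\beta-3/2}z^{3/2}\big)+\Oc(|z|^{5/2}).
\end{equation}
If $\bA_p=0$, the error is $\Re(c\,t^{\beta-5/2}z^{5/2})+\Oc(|z|^{7/2})$. These expansions may be differentiated.

A \emph{cone} is a non-zero eigensection $u$ of degree $\alpha>1$ with $\bA_p=0$ for all $p$. Then $\partial_eu$ and $(e\times x)\cdot\nabla u$ are eigensections of degrees $\alpha-1$ and $\alpha$, with
\begin{equation}\label{eqn:A}
\bA_p(\partial_eu)=\tfrac32\bB_p\,e\cdot\nu_p,\qquad \bA_p((e\times x)\cdot\nabla u)=-\tfrac{3i}2\bB_p\,e\cdot\nu_p.
\end{equation}
A homogeneous harmonic map $\bC$ to a pod has finitely many singular rays \cite{TauZ}. If its degree exceeds $1$, it defines the cone $\pm d(\bC,o)$, which we also denote by $\bC$. A cone is \emph{cylindrical} if some $\partial_eu$ with $e\ne0$ vanishes. It is then a rotated multiple of $\Re(x_1+ix_2)^\alpha$, with $2\alpha\in\Z$.

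A homogeneous harmonic section of degree in $(-1,0)$ which is bounded on $S^2$ must vanish, as its eigenvalue would be negative. Applying this to derivatives gives:
\begin{equation}\label{eqn:inj}
\text{an eigensection of degree in $(0,1)$ with all $\bA_p=0$ is zero.}
\end{equation}

\begin{lem}[Taubes--Wu \cite{TW2}]\label{lem:had}
Let $E$ be an eigenspace at $\bp$. For nearby configurations, the corresponding spectral subspace has a smooth orthonormal frame. If each $p$ moves with velocity $\xi_p\in\C$ in the coordinate $z$, the derivative of the matrix of $-\Delta$ is the bilinear form
\[
\frac\pi2\sum_p\Re\big(\xi_p\bA_p(\phi)\bA_p(\psi)\big),\qquad\phi,\psi\in E.
\]
\end{lem}
\begin{proof}
Pull back by diffeomorphisms which move the points, with initial velocity $X$. This gives a smooth family of quadratic forms on a fixed space. The derivative on $\phi\in E$ is $-2\int\langle S,\nabla X\rangle$, where $S=d\phi\otimes d\phi-\frac12(|d\phi|^2-\mu\phi^2)g$. The tensor $S$ is divergence free, with leading term $\frac18\Re(\bA_p^2dz^2/z)$ at $p$. Integration by parts gives the formula.
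\end{proof}
A rotation has $\xi_p=-i\,e\cdot\nu_p$ and preserves the spectrum. Hence
\begin{equation}\label{eqn:cons}
\sum_p\Im\big(\bA_p(\phi)\bA_p(\psi)\nu_p\big)=0,\qquad\phi,\psi\in E.
\end{equation}

\section{Topological Part}\label{sec:top}

\begin{thm}\label{thm:cones}
A non-cylindrical cone of degree $\alpha$, with $\beta_4\geqslant\alpha$ or $\alpha<2$, is a rotated multiple of $\bT$.
\end{thm}

\subsection{Reduction to four points}

\begin{lem}\label{lem:nodal}
If a cone has $\beta_4\geqslant\alpha$ or $\alpha<2$, then $|\bp|\leqslant4$. If equality holds, then $\bB_p\ne0$ for all $p$, and $\alpha>3/2$.
\end{lem}
\begin{proof}
Let $k$ be the number of nodal domains on $S^2$. If $\beta_4\geqslant\alpha$, Courant's argument gives $k\leqslant4$. Indeed, otherwise some combination of the restrictions to four domains would be orthogonal to all lower eigensections, so it would be an eigensection vanishing on a fifth domain. If $\alpha<2$, the Faber--Krahn inequality shows that each domain is larger than the cap $\{x_3>1/\sqrt3\}$. This cap has area greater than $4\pi/5$, so again $k\leqslant4$.

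The vertices of the nodal graph have valences $d_v\geqslant3$, and they include $\bp$. Euler's formula gives $k\geqslant2+\sum_v(d_v/2-1)$. Thus $|\bp|\leqslant4$, and equality forces $k=4$ and $d_p=3$, that is, $\bB_p\ne0$. In that case some domain has area at most $\pi$. A cap of area $\pi$ lies in a lune of angle $2\pi/3$, whose first eigenfunction has degree $3/2$. So $\alpha>3/2$.
\end{proof}

\begin{lem}\label{lem:gap}
If $|\bp|=2m\leqslant4$, then $\mu_1<2\leqslant\mu_{m+2}$.
\end{lem}
\begin{proof}
We may assume $m\geqslant1$. Take a stereographic coordinate $\zeta$ with $\infty\notin\bp$, and let $R=\prod(\zeta-p)$. Complex sections have the form $f=F/\sqrt R$ with $F$ single-valued. Put $\varphi=\log|R|+2\log(1+|\zeta|^2)$. H\"ormander's estimate \cite{Hor} on $\C\setminus\bp$ says that
\[
\int|F|^2e^{-\varphi}\leqslant\int|F_{\bar\zeta}|^2e^{-\varphi}/\varphi_{\zeta\bar\zeta}
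\]
if $F$ is orthogonal to the holomorphic functions in $L^2(e^{-\varphi})$. These are the polynomials of degree at most $m$. Since $\int|df|^2=4\int|f_{\bar\zeta}|^2$, we obtain $2\int_{S^2}|f|^2\leqslant\int_{S^2}|df|^2$ on a subspace of codimension $m+1$.

For the upper bound, let $X=\Re(\sqrt R\,\partial_\zeta)$. This is an $\Lc_\bp$-valued conformal vector field, regular at $\infty$, so $\nabla^*\nabla X=X$. As an $\R^3$-valued section it satisfies $-\Delta X=2X+2(\dv X)x$. Hence $\int|dX|^2=2\int|X|^2$. If $\mu_1\geqslant2$, its components would be eigensections of eigenvalue $2$, forcing $\dv X=0$. But $\dv X$ is unbounded.
\end{proof}

\subsection{Triple configurations}
Now let $\bp\in(S^2)^4$ be a labelled configuration, where coincident points cancel in pairs. Call $\bp$ \emph{triple} if $\mu_1=\mu_2=\mu_3$. By Lemma \ref{lem:gap}, it then has four distinct points, and $\mu_3<2\leqslant\mu_4$. The regular tetrahedron is triple, with first eigensections $\partial_e\bT$. The set
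\[
\Uc=\{\bp:\ p_i\ne\pm p_j\text{ for }i\ne j\}
\]
is connected, as its complement has codimension two.

The map $p\mapsto[\nu_p]$ identifies $S^2$ with the conic $\{v\cdot v=0\}\subset\C P^2$, and $[\nu_{-p}]=[\bar\nu_p]$. Complex harmonic polynomials of degree $j$ restrict isomorphically to sections of a line bundle of degree $2j$ on this conic. So a non-zero one has at most $2j$ zeros, and the tensors $\nu^{\otimes j}$ at $2j+1$ distinct points are linearly independent.

Write $\Sym^j_0$ for the real trace-free symmetric $j$-tensors on $\R^3$. For $\bp\in\Uc$ and $j=2,3$, the map
\[
\Pi_j:\C^4\to\Sym_0^j,\qquad\Pi_j(c)=\sum_p\Re(c_p\nu_p^{\otimes j})
\]
is onto, because a tensor orthogonal to its image has eight zeros on the conic. Its kernel has dimension $3$ for $j=2$ and dimension $1$ for $j=3$. Call $c$ \emph{balanced} if
\begin{equation}\label{eqn:bal}
\sum_p\Im(c_p\nu_p^{\otimes3})=0.
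\end{equation}
The balanced vectors form a real line bundle over $\Uc$, where we identify $c_p$ with the tensor $c_p\nu_p^{\otimes3}$. By linear independence, a non-zero balanced vector has no zero entry.

\begin{lem}\label{lem:triple}
At a triple configuration, the first eigenspace is $\{\partial_eu:e\in\R^3\}$ for a cone $u$ of degree $\alpha\in(3/2,2)$. The vector $(\bB_p^2)$ is non-zero and balanced, and $\bp\in\Uc$.
\end{lem}
\begin{proof}
Let $E$ be the first eigenspace, of degree $\beta\in(0,1)$. Consider
\[
E\otimes\R^3\to\C^4,\qquad\Phi\mapsto(\nu_p\cdot\bA_p(\Phi))_p.
\]
By \eqref{eqn:cons}, its image annihilates $\bA(E)$ under the non-degenerate pairing $\sum\Im(a_pb_p)$. By \eqref{eqn:inj}, $\dim\bA(E)=3$. So the image has dimension at most $5$, and the kernel has dimension at least $4$.

Let $\Phi$ lie in the kernel. The harmonic sections $\dv\Phi$ and $x\cdot\curl\Phi$ are bounded on $S^2$, because their $z^{-1/2}$ coefficients are multiples of $\nu_p\cdot\bA_p(\Phi)$. Here we use $p\times\nu_p=-i\nu_p$. The first has degree $\beta-1$ and so vanishes. The second lies in $E$. We can therefore choose $\Phi\ne0$ for which both vanish.

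Then $W=\curl\Phi$ is curl free, and $0=\nabla(x\cdot W)=\beta W$. Thus $\Phi=\nabla u$, where $u=x\cdot\Phi/(\beta+1)$ is a cone of degree $\beta+1$. Lemma \ref{lem:nodal} applies to $u$. By \eqref{eqn:A} its derivatives span $E$, and \eqref{eqn:cons} shows that $(\bB_p^2)$ is balanced.

If two points were antipodal, \eqref{eqn:bal} would involve at most six distinct points of the conic, so each would occur twice. Then $\bp$ would lie on a great circle. Neumann conditions along this circle would give $\mu_3\geqslant2$, a contradiction.
\end{proof}

The configuration determines $(\bB_p^2)$ up to a real factor. The key point is that it also determines the sign of this factor.

\begin{lem}\label{lem:sign}
There is a continuous choice of non-zero balanced vectors $c^0(\bp)$ over $\Uc$, such that $(\bB_p^2)$ is a positive multiple of $c^0(\bp)$ at every triple configuration.
\end{lem}
\begin{proof}
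For a balanced $c\ne0$, put $\sigma_p=c_p\prod_{q\ne p}(q\cdot\nu_p)\ne0$. Contracting \eqref{eqn:bal} with the three vectors $q\ne p$ shows that $\sigma_p$ is real. For the coefficients of $\bT$, the four numbers $\sigma_p$ are equal by symmetry. Since $\Uc$ is connected, they always have a common sign. It suffices to prove that, for $c_p=\bB_p^2$, this sign is the same at all triple configurations.

For $\bp\in\Uc$, let $H$ be a non-zero complex trace-free symmetric form whose zeros on the conic are the four points $[\bar\nu_p]$. It is unique up to scale. Comparing zeros gives
\[
H(v,v)\bar H(v,v)=k\prod_q(q\cdot v)\qquad\text{whenever }v\cdot v=0.
\]
Here $k$ is real and non-zero, so its sign is constant on $\Uc$. Differentiating at $\nu_p$ in the tangent direction $p$ gives
\begin{equation}\label{eqn:k}
2c_pH(\nu_p,\nu_p)\bar H(\nu_p,p)=k\sigma_p.
\end{equation}

At a triple configuration let $w=\sum H_{ij}\partial_i\partial_ju$, restricted to $S^2$. Since $H(\bar\nu_p,\bar\nu_p)=0$, the expansion \eqref{eqn:exp} gives
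\[
w=a_pz^{-1/2}+a_p'z^{1/2}+b_p\bar z^{1/2}+\Oc(|z|^{3/2}),
\]
with
\[
a_p=\tfrac38\bB_pH(\nu_p,\nu_p),\qquad b_p=\tfrac32(\alpha-\tfrac32)\bar\bB_pH(\bar\nu_p,p).
\]
The coordinate $z$ agrees with a conformal coordinate up to $\Oc(|z|^3)$. Apply Stokes' theorem to $\bar w\,\bar\partial w$ outside small discs around $\bp$. This yields
\[
\int\big(|w_{\bar\zeta}|^2+\bar w\,w_{\zeta\bar\zeta}\big)=-\frac\pi2\sum_p\bar a_pb_p.
\]
The left side is positive, because $\Delta_{S^2}w=(2-\alpha)(\alpha-1)w$. Using \eqref{eqn:k} and $\alpha>3/2$, we conclude that $k\sum\sigma_p<0$.
\end{proof}

The same algebra recovers a result of Chen--He \cite{CH1}.

\begin{lem}\label{lem:four}
The eigenspace containing $\bT$ is spanned by $\bT$ and its infinitesimal rotations. The same holds for $\bY$.
\end{lem}
\begin{proof}
Let $\phi$ lie in this eigenspace, and let $\bB_p$ be the coefficients of $\bT$. By \eqref{eqn:A} and \eqref{eqn:cons}, $(\bB_p\bA_p(\phi))\in\ker\Pi_2$. The rotations fill this kernel, so after subtracting one of them $\bA(\phi)=0$. Now \eqref{eqn:cons} for $\partial_i\phi$ and $\partial_j\bT$ shows that $(\bB_p\bB_p(\phi))$ is balanced. After subtracting a multiple of $\bT$ we have $\bB(\phi)=0$, and \eqref{eqn:inj} gives $\nabla\phi=0$.

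For two antipodal points, separation of variables gives the degrees $\frac12,\frac32,\ldots$ with multiplicities $2,4,\ldots$. This proves the statement for $\bY$.
\end{proof}

\subsection{Counting triple configurations}

\begin{prop}\label{prop:count}
Every triple configuration is a regular tetrahedron.
\end{prop}
\begin{proof}
\textbf{Continuity through collisions} (compare \cite{TW2}). A configuration is the zero divisor of a holomorphic section $R$ of $TS^2\otimes_\C TS^2$. We realise $\Lc_\bp$ as the line field $\{v:v\otimes v\in\R_{\geqslant0}R\}$. Let $G_R$ be projection to this line field followed by $(1-\Delta)^{-1}$. It is a compact operator on the fixed space $L^2(TS^2)$.

Suppose $R_j\to R\ne0$ and $f_j\rightharpoonup f$. The sections $G_{R_j}f_j$ have bounded energy, so they are bounded in $L^4$. They subconverge in $L^2$ away from the zeros of $R$, and hence on $S^2$. The limit has finite energy and solves the limiting equation. Points have zero capacity, so the limit is $G_Rf$. Therefore $G_R$ is norm continuous in $R$.

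It follows that the $\mu_j$ are continuous on $(S^2)^4$. Over $\{\mu_2<\mu_3\}$, the trace-free symmetric endomorphisms of the span of the first two eigensections form a rank two bundle $\Nc$. It is independent of the choice of $R$ and is $SO(3)$-equivariant, because isomorphisms between models of $\Lc_\bp$ are unique up to sign. The Laplacian defines a section $\tau$ of $\Nc$, which vanishes exactly where $\mu_1=\mu_2$.

\textbf{A characteristic class.} Fix $p_4$ at the north pole. The remaining circle acts freely on $(S^2)^3$ outside eight fixed points, with quotient an oriented $5$-manifold $X$. Let $X'\subset X$ be the complement of the triple configurations. The zero set of $\tau$ is closed in $X'$. By excision, the product of the relative Euler class $e(\Nc,\tau)$ with $e(\Nc)$ defines a class
\[
\chi\in H^4(X';\Z).
\]
Each factor is twisted by the orientation system of $\Nc$, and the product is untwisted. The class $\chi$ vanishes on $\{\mu_1<\mu_2\}$ and equals $e(\Nc)^2$ on $\{\mu_2<\mu_3\}$.

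\textbf{The fixed points.} The link of each fixed point in $X$ is a copy of $\C P^2$. At four of them the bundle $\Lc_\bp$ is trivial. Then $\mu_1<\mu_2$ nearby, and $\chi$ vanishes on the link. At the other four there are two antipodal branch points. The first eigenspace is spanned by the real and imaginary parts of $(x_1+ix_2)^{1/2}$, so the circle acts on the fibre of $\Nc$ with weight $\pm1$. Thus $e(\Nc)$ generates $H^2(\C P^2)$, and $\chi$ has value $\pm1$ on the link.

\textbf{The triple configurations.} For $\bp\in\Uc$, the map $\xi\mapsto\Pi_2(c^0\xi)$ is onto, and it kills the rotations by \eqref{eqn:bal}. It induces an isomorphism $J_\bp:T_{[\bp]}X\to\Sym_0^2$. The sign of its determinant is constant on $\Uc$.

Near a triple configuration let $h\in\Sym^2_0$ be the trace-free part of $-\Delta$ on the span of the first three eigensections, in an orthonormal frame. Let $G$ be the Gram matrix of the $\partial_iu$, and choose the frame at $\bp$ to be their orthonormalisation by $G^{-1/2}$. By Lemmas \ref{lem:had} and \ref{lem:sign}, $dh(\xi)$ is a positive multiple of the trace-free part of $G^{-1/2}J_\bp(\xi)G^{-1/2}$. For every positive definite $G$, this operation is an automorphism of $\Sym^2_0$, since no non-zero multiple of $G$ is trace-free. It therefore preserves orientation. So the triple configurations are isolated in $X$, and $h$ has the same local degree $\pm1$ at all of them.

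The value of $\chi$ on a small sphere around such a point is this degree times its value for the tautological family of matrices over $S^4\subset\Sym^2_0$. In that family, $\{\mu_2<\mu_3\}$ is a disc bundle in $\Sym^2_0(\ell^\perp)$ over the space $\R P^2$ of top eigenlines $\ell$, and $\tau$ is the tautological section. By the Thom isomorphism, the value is the twisted Euler number of this bundle, up to sign. Its pullback to $S^2$ is $\Sym^2_0(TS^2)$, with Euler number $\pm4$. So the value is $\pm2$.

\textbf{Conclusion.} Let $n$ be the number of triple configurations in $X$, which is finite by compactness. The $n$ spheres and the eight links together bound a compact oriented manifold in $X'$. Hence $2n\leqslant4$. The two orientations of the labelled regular tetrahedron already give two points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Lemma \ref{lem:nodal} gives $|\bp|\leqslant4$. The three derivatives of the cone are independent eigensections of degree $\alpha-1$. They span the first eigenspace: this is immediate if $\beta_4\geqslant\alpha$, and follows from Lemma \ref{lem:gap} if $\alpha<2$. So $\bp$ is a regular tetrahedron and $\alpha=\alpha_{\bT}$. By Lemma \ref{lem:four} and \eqref{eqn:A}, the cone is a multiple of $\bT$.
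\end{proof}

\section{Analytical Preparations}\label{sec:an}
Fix a pod $P$ and a homogeneous harmonic map $\bC:\R^3\to P$ of degree $\alpha>1$, with $\int_{S^2}d(\bC,o)^2=1$. Put $\lambda=\alpha(\alpha+1)$.

\begin{prop}\label{prop:unique}
Let $U$ be a harmonic map to $P$, and let $K$ be a compact subset of its domain. For every $\eps>0$ there is $\delta>0$ with the following property. Suppose that $x\in K$, $U(x)=o$ and $\ord(x)\geqslant\alpha$, and that for some $r_1\leqslant\delta$,
\[
N(x,r_1)\leqslant\alpha+\delta,\qquad\sup_{S^2}d(U_{x,r_1},\bC)\leqslant\delta.
\]
Then $\sup_{S^2}d(U_{x,r},\bC)\leqslant\eps$ for all $r\leqslant r_1$.

In particular, tangent cones are unique. If the tangent cone at $x$ is a rotated multiple of $\bY$ or $\bT$, then $U_{x,r}$ and $N(x,r)$ converge at a rate $\Oc(r^\kappa)$ with $\kappa>0$.
\end{prop}

\subsection{Finite dimensional reduction}
For $V=(v_i):S^2\to P$ put $|V|=\sum v_i$ and $\hat v_i=v_i-\sum_{j\ne i}v_j$, and define
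\[
\Fc(V)=\int_{S^2}|\nabla V|^2-\lambda|V|^2.
\]
Call a Lipschitz map $V$ \emph{regular} if two conditions hold. First, outside a closed $\mathcal H^1$-null set it takes values locally in a union of two legs, where it is a real $C^1\cap W^{2,2}$ function with $0$ as a regular value. Second, the \emph{error} $f=(\Delta+\lambda)|V|$, defined on $\{V\ne o\}$, lies in $L^2$.

For regular $V$ and any $V'\in W^{1,2}(S^2,P)$, put $\xi=\hat v_i'-v_i$ on $\{v_i>0\}$. Then $|\xi|=d(V,V')$, and as in \cite{WZ},
\begin{equation}\label{eqn:conv}
\Fc(V')\geqslant\Fc(V)+\int\big(|\nabla\xi|^2-\lambda\xi^2-2f\xi\big).
\end{equation}
To see this, expand $\hat v_i'=v_i+\xi$ on $\{v_i>0\}$ and integrate by parts. A curve separating legs $i$ and $j$ contributes $-2\int|\nabla V|(\hat v_i'+\hat v_j')\geqslant0$. By truncation we may assume $V'$ bounded, and then the exceptional set is removed by cut-offs whose gradients tend to zero in $L^1$.

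Choose finitely many small disjoint closed discs $Q_k\subset\{\bC\ne o\}$ which cover all but a small area of $S^2$. If $\bC$ maps $Q_k$ to leg $i$, let $\ell_kV=|Q_k|^{-1/2}\int_{Q_k}\hat v_i$. For a function $\xi$ let $\ell_k\xi=|Q_k|^{-1/2}\int_{Q_k}\xi$. Put $\Lambda=\lambda+1$. We apply the Poincar\'e inequality on each $Q_k$, and the H\"older and Sobolev inequalities for $|\xi|$ on the remainder. For a suitable choice of discs this gives
\begin{equation}\label{eqn:coer}
\int(|\nabla\xi|^2-\lambda\xi^2)+\Lambda|\ell\xi|^2\geqslant\frac12\int(|\nabla\xi|^2+\xi^2).
\end{equation}
Define $\Fc_a(V)=\Fc(V)+\Lambda|\ell V-a|^2$, $F(a)=\inf\Fc_a$ and $a_0=\ell\bC$.

\begin{lem}\label{lem:red}
For $a$ near $a_0$, $\Fc_a$ has a unique minimiser $V_a$. It is regular, and $V_a\to\bC$ uniformly as $a\to a_0$. The function $F$ is $C^1$, with $F(a_0)=0$. If $V$ is regular and uniformly close to $\bC$, with error $f$, then for $a=\ell V$,
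\begin{equation}\label{eqn:red}
\Fc(V)\leqslant F(a)+C\|f\|^2_{L^2},\qquad|\nabla F(a)|\leqslant C\|f\|_{L^2}.
\end{equation}
\end{lem}
\begin{proof}
For regular $V$ close to $\bC$, \eqref{eqn:conv} and \eqref{eqn:coer} give
\begin{equation}\label{eqn:strong}
\Fc_a(V')\geqslant\Fc_a(V)+\tfrac12\|d(V,V')\|^2_{W^{1,2}}-2\int f\xi+2\Lambda(\ell V-a)\cdot\ell\xi.
\end{equation}
Taking $V=\bC$, we see that minimisers exist and satisfy $\|d(V_a,\bC)\|_{W^{1,2}}\leqslant C|a-a_0|$. Morrey's argument in dimension two gives a uniform H\"older bound, so the convergence is uniform. Near $Q_k$ the map $V_a$ therefore takes values in one leg, and its error is $\Lambda(\ell_kV_a-a_k)|Q_k|^{-1/2}1_{Q_k}$.

Away from the $Q_k$, minimality gives $(\Delta+\lambda)v_i\geqslant0$ and $(\Delta+\lambda)\hat v_i\leqslant0$. By \cite{CTV,HHOT1}, a solution of these inequalities is Lipschitz, and its nodal set is a locally finite graph. The vertices have valence at least three, and across each edge $v_i-v_j$ is smooth with non-zero gradient. So $V_a$ is regular. The inequalities also say that $|x|^\alpha V_a$ is a harmonic map there \cite{WZ}.

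For $V=V_a$ the last two terms of \eqref{eqn:strong} cancel. This gives uniqueness, hence continuity in $a$, and hence $\nabla F(a)=2\Lambda(a-\ell V_a)$. Finally take $a=\ell V$ and $V'=V_a$ in \eqref{eqn:strong}. Since $F(a)\leqslant\Fc(V)$, we get $\|d(V,V_a)\|_{L^2}\leqslant C\|f\|_{L^2}$, and \eqref{eqn:red} follows.
\end{proof}

\subsection{Definability of the reduced energy}
\emph{Definable} means definable in the structure $\R_{\rm an,exp}$, generated by the exponential and by analytic functions restricted to compact boxes. This structure is o-minimal \cite{vdDM}. In particular, definable sets have finite decompositions into cells.

Let $c_i$ be the zeros of $d\bC$ on $S^2$. Fix $\rho$ so small that the geodesic discs $D(c_i,\rho)$ are disjoint from each other and from the $Q_k$, and have first Dirichlet eigenvalue much larger than $\lambda$. Consider sets $\bp\subset\bigcup D(c_i,\rho/20)$ whose parity in each disc matches the monodromy of $\bC$. Outside the discs, identify $\Lc_\bp$ with the bundle of $\bC$, and trivialise it on $Q_k$ by the sign of $\bC$. Put
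\[
E(\bp,a)=\min_{v\in W^{1,2}(\Lc_\bp)}\Big\{\int(|\nabla v|^2-\lambda v^2)+\Lambda|\ell v-a|^2\Big\}.
\]
The minimiser is unique by \eqref{eqn:coer}, and $E$ is smooth while the points stay distinct.

\begin{lem}\label{lem:def}
For a fixed number of distinct points, $E$ is definable.
\end{lem}
\begin{proof}
\textbf{Cutting the sphere.} If the cluster $\bp\cap D(c_i,\rho)$ is non-empty, choose a point $c$ in it and cut along $\partial D(c_i,\rho)$ and $\partial D(c,\rho/2)$. Inductively, let a cluster $S\ni c$ of diameter $d>0$ be enclosed by a cut $\partial D(c,\rho')$ with $\rho'\geqslant4d$. For some $\eta=100^{-j}$ with $1\leqslant j\leqslant|\bp|^2$, no distance in $S$ lies between $\eta d/4$ and $3\eta d$. So $S$ splits into smaller clusters of diameter at most $\eta d/4$, at mutual distance at least $3\eta d$. Choose a point $c'$ in each, and cut along $\partial D(c,2d)$ and the circles $\partial D(c',\eta d)$. Stop at single points.

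There are finitely many possible sequences of choices, each valid on a definable set of configurations. Fix one. The sphere is cut into a fixed outer piece, \emph{thick pieces} which are discs with holes of comparable size, and \emph{necks} which are round annuli or punctured discs. Parametrise the circles by angle, using an analytic frame on each $D(c_i,\rho)$. Boundary values then lie in a fixed Hilbert space $\mathcal H$ of periodic or antiperiodic $H^{1/2}$ functions. Minimising on each piece with given boundary values expresses $E$ as the minimum of a quadratic polynomial on $\mathcal H$. Only the outer piece involves $a$.

We claim that the other pieces contribute forms $A(\theta(\bp))$, where $\theta$ is a bounded definable map to some $\R^n$, and $A$ is analytic near the closure of its image.

\textbf{Thick pieces.} Rescale the piece to unit size. Its metric, its potential and its parametrised boundary circles depend analytically on $c$, $d$ and the rescaled centres of the holes. This remains true at $d=0$, and the circles stay uniformly apart. Locally in these parameters we pull back to a fixed domain, by diffeomorphisms depending analytically on them. The Dirichlet problem is coercive, so the boundary form is analytic.

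\textbf{Necks.} In a rescaled stereographic coordinate a neck is $\{q<r<1\}$, with $0\leqslant q\leqslant\frac12$. The equation for the Fourier mode $k\in\frac12\Z_{\geqslant0}$ is
\[
(r\partial_r)^2v-k^2v+\frac{4\lambda\eps^2r^2}{(1+\eps^2r^2)^2}\,v=0,\qquad 0<\eps\leqslant\rho.
\]
For $k>0$ the Frobenius method gives the solutions
\[
r^kf_k(\eps^2r^2),\qquad q^k\big(r^{-k}h_k(\eps^2r^2)+b_k\eps^{2k}r^kf_k(\eps^2r^2)\log r\big),
\]
where $f_k(0)=h_k(0)=1$, and $b_k=0$ unless $k$ is an integer. The non-zero divisors $4j(j\pm k)$ in the recursion have absolute value at least $2j$. So $|b_k|\leqslant C^k$, and $f_k,h_k$ are holomorphic and uniformly bounded on a fixed disc.

The boundary values of these two solutions are holomorphic functions of $\eps$, $q^{1/2}$ and $q\log q$, regarded as independent bounded variables. For small $\rho$ their matrix is uniformly close to $\left(\begin{smallmatrix}1&q^k\\q^k&1\end{smallmatrix}\right)$ on a fixed complex neighbourhood. The boundary values of their $r\partial_r$ derivatives are holomorphic and $\Oc(k)$. So the modes $k>0$ together give a bounded holomorphic family of forms on $H^{1/2}$. For a punctured disc only the first solution is used. The mode $k=0$ gives a $2\times2$ matrix with bounded definable entries, which we add to $\theta$. This proves the claim.

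\textbf{Conclusion.} Each circle bounds a thick piece. Hence the total form is at least $c\|v\|_{H^{1/2}}^2-C\|v\|^2_{L^2}$, uniformly in $\bp$. It is therefore uniformly coercive on a fixed subspace of finite codimension. Minimising over that subspace preserves analyticity in $\theta$. What remains is the minimum of a quadratic polynomial in finitely many variables with definable coefficients.
\end{proof}

\begin{lem}\label{lem:KL}
There is a continuous concave increasing function $\varphi$, with $\varphi(0)=0$ and $C^1$ away from $0$, such that
\[
\varphi'(F(a))\,|\nabla F(a)|\geqslant1
\]
whenever $a$ is near $a_0$ and $F(a)>0$. If $\bC$ is a rotated multiple of $\bY$ or $\bT$, we can take $\varphi(y)=C\sqrt y$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:basic}(2), the vertices of the nodal graph of $V_a$ lie in the discs $D(c_i,\rho/20)$. No nodal domain fits inside $D(c_i,\rho)$. So the graph in this disc is a forest, with the same number of ends as for $\bC$. Thus the number of vertices is bounded.

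Let $\bp$ be the set of vertices of odd valence. The section $\pm|V_a|$ of $\Lc_\bp$ solves the Euler--Lagrange equation for $E(\bp,a)$, so $F(a)=E(\bp,a)$. It is Lipschitz, so all its coefficients $\bA_p$ vanish. The computation in Lemma \ref{lem:had} then gives $\partial_\bp E=0$.

Hence $F(a)$ is a critical value of one of finitely many smooth definable functions $E(\cdot,a)$. These values form a definable subset of $\R$ of measure zero, so they are finite in number. After a cell decomposition of the $a$-space, they form finitely many disjoint continuous graphs over each cell. Since $F$ is continuous, it follows one graph over each cell. So $F$ is definable.

The stated inequality, for a positive $C^1$ definable function on a bounded open set, is Kurdyka's theorem \cite{Kurdyka}. His function $\varphi$ is definable, so $\varphi'$ is monotone near $0$, and we can arrange concavity.

For $\bY$ and $\bT$, let $\bC_a$ be a rotated multiple of $\bC$ nearest to $V_a$ in $L^2$, and put $d=d(V_a,\bC_a)$. The error $f$ of $V_a$ has $L^2$ norm $\frac12|\nabla F(a)|$. Adding \eqref{eqn:conv} for the two orderings of these maps gives
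\[
\|\nabla d\|_{L^2}^2\leqslant\lambda\|d\|_{L^2}^2+\|f\|_{L^2}\|d\|_{L^2}.
\]
Suppose that $\|f\|_{L^2}=o(\|d\|_{L^2})$ along a sequence $a\to a_0$. Then the normalised differences converge in $L^2$ to a unit eigensection of eigenvalue $\lambda$. By Lemma \ref{lem:four} it is tangent to the family of rotated multiples, which contradicts the choice of $\bC_a$. Thus $\|d\|_{L^2}\leqslant C\|f\|_{L^2}$. Since $\Fc(\bC_a)=0$, \eqref{eqn:conv} gives $F(a)\leqslant C|\nabla F(a)|^2$.
\end{proof}

\subsection{Uniqueness of tangent cones}
\begin{proof}[Proof of Proposition \ref{prop:unique}]
Write $r=e^{-t}$, $V_t=U_{x,r}|_{S^2}$ and $N=N(x,r)$. All norms in this proof are $L^2(S^2)$ norms, and $\|\dot V_t\|$ is the speed of $V_t$. The first variation formulae of \cite[Section 2]{GS} give
\begin{equation}\label{eqn:var}
-\frac{dN}{dt}=2\|\dot V_t\|^2+\Oc(r^2),\qquad\|\nabla V_t\|^2=N^2+N+\|\dot V_t\|^2+\Oc(r^2).
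\end{equation}
Put $y=N-\alpha+r$. Since $\ord(x)\geqslant\alpha$, for $r\leqslant r_1$ and small $\delta$ we have
\[
\tfrac12r\leqslant y\leqslant2\delta,\qquad-y'\geqslant\|\dot V_t\|^2+\tfrac12r.
\]
The frequency bound makes the maps $V_t$ uniformly Lipschitz. By Theorem \ref{thm:basic}(4) and Sard's theorem, $V_t$ is regular for almost every $t$. We claim that its error $f_t$ satisfies
\begin{equation}\label{eqn:slice}
\int_{t+1}^{t+2}\|f_s\|^2ds\leqslant C\big(\vartheta^2+y(t)^2\big),\qquad\text{where }\vartheta^2=y(t)-y(t+3).
\end{equation}

Rescale the corresponding annulus, and the map, to unit size. The metric is Euclidean up to $\Oc(r^2)$, and $u=\pm d(U,o)$ is a harmonic section off $Z_0=Z\cap U^{-1}(o)$. Caccioppoli's inequality holds for any section $w$ whose norm is continuous and vanishes on $Z_0$: test with a cut-off of $(1-\eta/|w|)_+w$ and let $\eta\to0$. For $w=du$, this and the Bochner formula bound $\nabla^2u$ in $L^2$. Next take $w=(\varrho\partial_\varrho-\alpha)u$, where $\varrho$ is the rescaled radius. Its Laplacian is $\Oc(r^2)$ in $L^2$, and its $L^2$ norm is at most $C(\vartheta+y(t))$. So $\nabla w$ obeys the same bound on a smaller annulus. Up to a bounded factor and a term $\Oc(r^2)$ in $L^2$, the error $f_s$ is $(\varrho\partial_\varrho+\alpha+1)w$. This proves \eqref{eqn:slice}.

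Suppose now that $V_t$ is close to $\bC$. It stays close on $[t,t+3]$, because $\vartheta$ is small. Choose a regular slice $V_s$, with $s\in[t+1,t+2]$ and $\|f_s\|\leqslant C(\vartheta+y(t))$, and put $a=\ell V_s$. By \eqref{eqn:var} and \eqref{eqn:red},
\[
y(t)\leqslant y(s)+\vartheta^2\leqslant\Fc(V_s)+C\vartheta^2\leqslant F(a)+C\vartheta^2+Cy(t)^2.
\]
So either $y(t)\leqslant C\vartheta^2$, or $F(a)\geqslant y(t)/4$. In the second case, Lemma \ref{lem:KL} gives
\[
1\leqslant C\varphi'(y(t)/4)\,(\vartheta+y(t)).
\]
The last term can be absorbed, since $y\varphi'(y/4)\leqslant4\varphi(y/4)$ is small. In both cases $\Phi'(y(t))\vartheta\geqslant c>0$, where $\Phi(y)=\varphi(y/4)+\sqrt y$. By concavity,
\[
\int_t^{t+3}\|\dot V_s\|ds\leqslant\sqrt3\,\vartheta\leqslant C\big(\Phi(y(t))-\Phi(y(t+3))\big).
\]
Summing, the total length of the path is at most $C\Phi(2\delta)$ for as long as it stays near $\bC$. For small $\delta$ it therefore stays near $\bC$ for all time, and it converges. Taking $\bC$ to be any tangent cone at $x$ proves uniqueness.

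If $\varphi=C\sqrt y$, we get $y(t)\leqslant C(y(t)-y(t+3))$. Thus $y$ decays exponentially, which gives the rate.
\end{proof}

\begin{cor}\label{cor:plateau}
Suppose that each point of $Z$ is a non-degenerate critical point of a single-valued local primitive, or has a rotated multiple of $\bY$ or $\bT$ as its tangent cone. Then $dU$ is of Plateau type.
\end{cor}
\begin{proof}
At a point of type $\bY$ or $\bT$ we have $N=\alpha+\Oc(r^\kappa)$. So the normalising factor in $U_{x,r}$ is $cr^\alpha(1+\Oc(r^\kappa))$ with $c>0$. This gives the required expansions.

Let $x_0$ be of type $\bY$. By upper semicontinuity, all nearby points of $Z$ are of type $\bY$. They map to $U(x_0)$, since their order is not an integer. Proposition \ref{prop:unique} applies to all of them with the same cone and initial scale. Rescaling by the distance between two such points, we see that the chord joining them tends to the axis of this cone as both approach $x_0$. Each small disc normal to the axis meets $Z$, because its boundary has monodromy $-1$. So $Z$ is locally a graph over the axis. It is strictly differentiable at every point, hence $C^1$.

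If $x_0$ is of type $\bT$, the same argument applies to $U_{x_0,r}$ on a fixed annulus, uniformly as $r\to0$. Thus $Z$ consists locally of four arcs, whose tangents converge to the rays of the cone.
\end{proof}

\section{Perturbative Part}\label{sec:pert}

\subsection{Four-parameter families}
We treat the two theorems together. For Theorem \ref{thm:dir}, let $\Gc$ be the space of non-constant Lipschitz boundary values. The harmonic extension $U_g$ of $g\in\Gc$ is continuous up to the boundary \cite{CTV}, and it depends continuously on $g$ by the maximum principle.

For Theorem \ref{mainthm}, the action is proper in the sense that the displacement function of a finite generating set has bounded sublevel sets. So equivariant harmonic maps exist \cite{KS2}. Let $\Gc$ be the set of metrics for which one of them has non-trivial $\Lc$ on $M\setminus Z$. For the other metrics there is nothing to prove.

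\begin{lem}
The set $\Gc$ is open. For $g\in\Gc$ the equivariant harmonic map $U_g$ is unique, and it depends continuously on $g$.
\end{lem}
\begin{proof}
Let $U$ have non-trivial $\Lc$, and let $U_j$ be harmonic for $g_j\to g$. By properness and the Lipschitz bound, a subsequence converges to an equivariant harmonic map $U'$ to an ultrapower of $\Tc$. By convexity, the geodesic interpolations between $U$ and $U'$ are harmonic. If $U'\ne U$, Lemma \ref{lem:lin} applied to them gives a non-zero bounded harmonic section of $\Lc$. Such a section is parallel, which is impossible. So $U_j\to U$, and all the assertions follow.
\end{proof}

In both settings $\Gc$ is a Baire space. By uniqueness we may replace $\Tc$ by the closed convex hull of an orbit. The target is then separable, so it has countably many branch points.

\begin{lem}\label{lem:runge}
Fix $g\in\Gc$ and $x_0\in Z$. Let $\psi_1,\ldots,\psi_4$ be the first four homogeneous harmonic sections for the tangent cone at $x_0$, and let $\eta>0$. For every small $r$ there are a continuous family $g_s\in\Gc$, for small $s\in\R^4$ with $g_0=g$, and harmonic sections $\phi_1,\ldots,\phi_4$ of $\Lc$ on $B_{4r}(x_0)$, with the following properties.
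\begin{enumerate}
\item[\textnormal{(1)}] The metric on $B_{4r}(x_0)$ is independent of $s$.
\item[\textnormal{(2)}] If $s,s'\to0$ and $(s'-s)/|s'-s|\to\sigma$, then
\[
\frac{U_{g_{s'}}-U_{g_s}}{|s'-s|}\to\sum_j\sigma_j\phi_j
\]
on this ball, in the sense of Lemma \ref{lem:lin}.
\item[\textnormal{(3)}] As $r\to0$, the sections $\phi_j(\exp_{x_0}r\,\cdot)$ are locally bounded and converge off the singular rays. The limit is within $\eta$ of $\psi_j$ in $L^2(B_4)$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{On the cone.} For $X\in L^2$, the equation $\Delta\phi=\dv X$ has a unique solution with $\phi\in L^6$ and $\nabla\phi\in L^2$, depending continuously on $X$. Take
\[
X=b(|x|)\,\psi_j(x/|x|)\,x/|x|,
\]
where $b\geqslant0$ is a bump function supported in $(5,6)$. Separation of variables gives
\[
\phi=-\frac{1+\beta_j}{1+2\beta_j}\Big(\int b(\varrho)\varrho^{-\beta_j}d\varrho\Big)\psi_j\qquad\text{on }B_5.
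\]
By approximation, there are smooth $X_j$, compactly supported in this annulus away from the singular rays, whose solutions are within $\eta$ of $\psi_j$.

\textbf{Varying the metric.} Transplant $r^{-1}X_j(\cdot/r)$ to the annulus around $x_0$. For small $r$ its support avoids $Z$. So it can be written as $(h_j-\frac12(\operatorname{tr}h_j)g)\nabla U_g$, for a smooth symmetric tensor $h_j$ with the same support. Put $g_s=g+\sum s_jh_j$.

Since $\Lc$ is non-trivial, we have $\|\phi\|_{L^6}\leqslant C\|\nabla\phi\|_{L^2}$ on $M$. Hence \eqref{eqn:lin} with $h=h_j$ has a unique bounded solution $\phi_j$. This Sobolev inequality and the energy estimate are scale invariant. So the rescaled solutions converge to those on the cone, which proves (3).

The ratio $\|d(U_{g_s},U_{g_{s'}})\|_{L^2}/|s-s'|$ stays bounded as $s,s'\to0$. Otherwise Lemma \ref{lem:lin} would produce a non-zero bounded harmonic section on $M$. The same lemma now gives (2).

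\textbf{Varying the boundary values.} With the same sources, solve the equation in $W^{1,2}_0(\Omega)$. This gives sections $\phi_j'$, harmonic on $B_{5r}(x_0)$, which satisfy (3).

Let $\Gamma\subset\partial\Omega$ be a disc whose closure is mapped into the interior of one leg. For $b_j\in C_c^\infty(\Gamma)$ put $g_s=g+\sum s_jb_j$. The maximum principle and Lemma \ref{lem:lin} give (2), where $\phi_j$ is the harmonic section with boundary values $b_j$.

It remains to approximate $\phi_j'$ in $L^2(B_{4r}(x_0))$ by such sections. Suppose that $f\in L^2(B_{4r}(x_0))$ annihilates all of them, and solve $\Delta G=f$ in $W_0^{1,2}(\Omega)$. Then $G$ has zero Cauchy data on $\Gamma$. By unique continuation it vanishes outside $\overline{B_{4r}(x_0)}$. Hence $\int f\phi_j'=0$, and the Hahn--Banach theorem gives the approximation.
\end{proof}

\subsection{Separation of nearby solutions}
Fix a point $o$ in the target, and a cone $\bC$ normalised by $\sup_{B_1}|\bC|=1$. Say that $U$ is \emph{$\eps$-modelled on $\bC$ in $B_r(x)$} if, for some $a>0$ and some normal coordinates at $x$,
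\[
\big|d(U(ry),o)-a|\bC(y)|\big|\leqslant\eps a,\qquad|y|\leqslant1.
\]
For two maps and a given centre, let $D(r)^2$ be the average of $d(U,U')^2$ over $B_r$.

\begin{lem}\label{lem:three}
Let $\bC$ have degree $\alpha$, and let $\gamma\in(0,\alpha)$ differ from every $\beta_j$. There is $\eps_1>0$ with the following property. Let $U,U'$ be harmonic for a metric on $B_1$ which is sufficiently close to the Euclidean one, and let both be $\eps_1$-modelled on $\bC$ in $B_1$. Then
\[
D(\tfrac12)\geqslant2^{-\gamma}D(1)\quad\Longrightarrow\quad D(\tfrac14)\geqslant2^{-\gamma}D(\tfrac12).
\]
\end{lem}
\begin{proof}
Suppose there are counterexamples with $\eps_1\to0$ and metrics tending to the Euclidean one. Rescale the targets so that the larger of the two constants $a$ is $1$, and pass to the limit. For each limit map, the distance to $o$ is a rotated multiple of $|\bC|$. So each sends $\tau y$, for $0\leqslant\tau\leqslant1$, to the point at fraction $\tau^\alpha$ of the segment from $o$ to the image of $y$. Convexity of the distance gives $D(\frac12)\leqslant2^{-\alpha}D(1)$ for the limits. As $\gamma<\alpha$, the two limits coincide.

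We may now apply Lemma \ref{lem:lin} with $\eps_j=D_j(\frac12)$. We obtain a non-zero locally bounded harmonic section $\phi$ on the cone, with $D_\phi(\frac12)\geqslant2^{-\gamma}D_\phi(1)$ and $D_\phi(\frac14)\leqslant2^{-\gamma}D_\phi(\frac12)$. Expanding in homogeneous sections, we find
\[
4^{\gamma t}D_\phi(2^{-t})^2=\sum_ja_j^2\,4^{(\gamma-\beta_j)t}.
\]
This is strictly convex in $t$, a contradiction.
\end{proof}

\begin{prop}\label{prop:generic}
For a residual set of $g\in\Gc$, every $x\in Z$ which $U_g$ maps to a branch point of the target has a rotated multiple of $\bY$ or $\bT$ as its tangent cone.
\end{prop}
\begin{proof}
\textbf{Choice of constants.} Let $\bC$ be any other cone defined by a homogeneous harmonic map, of degree $\alpha$. If it is not cylindrical, then $\beta_4<\alpha$ by Theorem \ref{thm:cones}. Choose $\beta_4<\gamma<\alpha'<\alpha$, with $\gamma$ different from every $\beta_j$. If it is cylindrical, then either $\alpha\geqslant2$ is an integer and $\beta_4=1$, or $\alpha\geqslant\frac52$ and $\beta_4=\frac32$. In this case take $\gamma=\alpha-\frac9{10}$ and $\alpha'=\alpha-\frac1{10}$.

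Say that $x$ has \emph{type $(\bC,o,k)$} if $U_g$ is $\eps$-modelled on $\bC$ in $B_r(x)$ for all $r\leqslant1/k$. Choose $\eps=\eps(\bC)$ so small that the following hold, at scales where the metric is sufficiently close to flat.
\begin{enumerate}
\item[(a)] A map which is $\eps$-modelled on $\bC$ in $B_{2r}(x')$ is $\eps_1$-modelled on $\bC$ in $B_r(x)$, whenever $|x-x'|\leqslant\eps r$.
\item[(b)] At a point of this type, $\sup_{B_{r/2}}d(U_g,o)\leqslant2^{-\alpha'}\sup_{B_r}d(U_g,o)$.
\item[(c)] The tangent cone at a point of this type has $\beta_4<\gamma$.
\item[(d)] If $\bC$ is not cylindrical, two sufficiently close points of this type, for the same map, coincide.
\end{enumerate}
Properties (a) and (b) follow from the definition. For (c), transplant four test sections supported away from the singular rays of $\bC$. If (d) failed as $\eps\to0$, rescaling would make $|\bC|$ homogeneous about two distinct points, hence translation invariant.

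\textbf{The residual set.} By separability, countably many of the uniform balls of radius $\eps(\bC)/2$ about $|\bC|$ cover all the cones under consideration. Take $\bC$ from this countable list, a branch point $o$, an integer $k$, and a closed ball $K$ from a countable basis of the domain. The parameters $g$ with a point of type $(\bC,o,k)$ in $K$ form a closed subset of $\Gc$. Remove the boundaries of all these sets. What remains is residual.

Suppose that a remaining parameter $g$ violates the conclusion at $x_0$. By Proposition \ref{prop:unique}, $x_0$ has one of the listed types. For every $K\ni x_0$, the parameter $g$ is interior to the corresponding closed set. So for any continuous family $g_s$ through $g$, we can choose points $x_s$ of this type for $U_{g_s}$, with $x_s\to x_0$ as $s\to0$.

\textbf{The H\"older estimate.} Take the family from Lemma \ref{lem:runge}, with $\eta$ and then $r$ small and fixed. By (c), every non-zero $\phi$ in the span of the $\phi_j$ satisfies $D_\phi(r/2)>2^{-\gamma}D_\phi(r)$. Consider the maps $U_{g_s}$ and $U_{g_{s'}}$, with centre $x_s$. By Lemma \ref{lem:runge}(2), for all small $s\ne s'$,
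\[
D(r/2)\geqslant2^{-\gamma}D(r),\qquad D(r)\geqslant c|s-s'|.
\]
By (a), we can iterate Lemma \ref{lem:three} through the scales $\varrho=2^{-j}r$ with $\eps\varrho\geqslant|x_s-x_{s'}|$. Together with (b), this gives
\[
c|s-s'|\varrho^\gamma\leqslant D(\varrho)\leqslant C\varrho^{\alpha'}
\]
at each such scale. Therefore
\begin{equation}\label{eqn:holder}
|s-s'|\leqslant C|x_s-x_{s'}|^{\alpha'-\gamma}.
\end{equation}

If $\bC$ is cylindrical, the exponent is $4/5$. So a neighbourhood of $0\in\R^4$ is the image of a subset of $\R^3$ under a $\frac45$-H\"older map. Such an image has Hausdorff dimension at most $15/4$, a contradiction.

If $\bC$ is not cylindrical, then $x_s$ is unique near $x_0$ by (d). Having a given type is a closed condition, so $x_s$ is continuous in $s$. By \eqref{eqn:holder}, $s\mapsto x_s$ is a continuous injection of an open subset of $\R^4$ into $\R^3$. This contradicts invariance of domain.
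\end{proof}

At the remaining points of $Z$, Theorem \ref{thm:basic}(3) shows that $U_g$ is locally an ordinary harmonic function.

\begin{prop}\label{prop:morse}
For a residual set of $g\in\Gc$, all these critical points are non-degenerate.
\end{prop}
\begin{proof}
Take balls $K\Subset K'$ from a countable basis. The condition that $U_g$ maps $K'$ into a geodesic, with a degenerate critical point in $K$, is closed. Remove the boundaries of these closed sets.

Suppose that a remaining parameter $g$ has a degenerate critical point $x_0$. Its tangent cone is a polynomial, so $\psi_2,\psi_3,\psi_4$ are linear. Use the corresponding three parameters in Lemma \ref{lem:runge}. We obtain harmonic functions $u_s$ near $x_0$, for small $s\in\R^3$, such that on a small ball
\[
|du_s-du_{s'}|\geqslant c|s-s'|,\qquad|\nabla^2u_s-\nabla^2u_{s'}|\leqslant C|s-s'|.
\]
Each $u_s$ has a degenerate critical point in this ball. Let $S$ be the set of all these points. Each $x\in S$ determines its parameter $s(x)$, and for $x,x'\in S$,
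\[
c|s(x')-s(x)|\leqslant|du_{s(x)}(x')|\leqslant|\nabla^2u_{s(x)}(x)(x'-x)|+C|x'-x|^2.
\]
So $s:S\to\R^3$ is Lipschitz, and its approximate differential is singular almost everywhere. By the area formula its image has measure zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainthm} and \ref{thm:dir}]
The statements about residual sets follow from Propositions \ref{prop:generic} and \ref{prop:morse} and Corollary \ref{cor:plateau}.

Suppose that $\Tc$ is simplicial and that $g$ satisfies the conclusions of both propositions. At a zero lying over a branch point, the order is less than $2$, and this persists for nearby points and metrics. By Theorem \ref{thm:cones}, the nearby zeros are of type $\bY$ or $\bT$. At any other zero, the nearby maps are real-valued Morse functions. As $M$ is compact, these conclusions hold on a neighbourhood of $g$. So they hold on an open dense subset of $\Gc$. Adding the interior of the complement of $\Gc$ gives an open dense set of metrics.
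\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The four nodal domains of $\bT$ are pairwise adjacent, so they map to four different legs. This excludes vertices in (1). For the example, use the trivalent Bass--Serre tree of $\Z_3*\Z_3$. The branching set is non-empty because $H^1(M;\R)=H^1(M;\Z_2)=0$.

In (2), $\pi_1(M)$ acts on a simplicial tree without a fixed point. Since $b_1(M)=0$, there is no fixed end and no non-zero single-valued harmonic $1$-form.

For (3), He--Wentworth--Zhang \cite[Theorem 1.1]{HWZ} show that taking the differential of the equivariant harmonic map defines a continuous surjection from the Morgan--Shalen boundary to Taubes' boundary. Choose a countable dense subset of the former. Its abelian length functions give single-valued forms. The others give actions without fixed points or ends, and we intersect the residual sets provided by Theorem \ref{mainthm}.
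\end{proof}

Two questions remain.
\begin{itemize}
\item Does Theorem \ref{mainthm} have an analogue for forms which do not come from trees? Theorem \ref{thm:cones} makes no use of a tree. In Section \ref{sec:pert}, however, we relied on the subharmonicity of the distance between two solutions.
\item Which transitions occur in generic one-parameter families? A non-degenerate quadratic cone lying over a branch point has exactly four sections of lower degree. It should therefore occur in codimension one, where the Donaldson--Yan functions characterised in \cite{LMZ} would describe the birth of a small circle. A complete list would require classifying the cones with $\beta_4<\alpha\leqslant\beta_5$.
\end{itemize}

\end{document}
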